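\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Weak type $(1,1)$ multipliers of the Ornstein--Uhlenbeck operator]{A characterization of the weak type $(1,1)$ multipliers and Riesz transforms of the Ornstein--Uhlenbeck operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

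\begin{abstract}
We determine all spectral multipliers $m(\Ls)$ of the Ornstein--Uhlenbeck operator which are of weak type $(1,1)$ for the Gauss measure. In every dimension, the necessary and sufficient condition is that $\sum m_kw^{-k-1}$ continue holomorphically to $\C\setminus[-1,1]$ and be dominated there by a multiple of $\dist(w,\{0,\pm1\})/\dist(w,[-1,1])^2$. We also determine all operators $\nabla^jm(\Ls)$ of weak type $(1,1)$, for every $j$, and all multipliers which are bounded on $L^q$ throughout an interval $p<q<p'$.
\end{abstract}
\maketitle

\section{Introduction}
Endow $\R^n$ with the probability measure $\dd\gamma=\pi^{-n/2}e^{-|x|^2}\dd x$. The Ornstein--Uhlenbeck operator
\[
\Ls=-\tfrac12\Delta+x\cdot\nabla
\]
has eigenvalues $0,1,2,\dots$ on $L^2(\gamma)$, and we write $\Pc_k$ for the corresponding projections. A bounded complex sequence $m=(m_k)_{k\ge0}$ defines the multiplier $m(\Ls)=\sum m_k\Pc_k$ and the generalized Riesz transforms $\nabla^jm(\Ls)$. Such an operator $T$ is of weak type $(1,1)$ if $\|Tf\|_{L^{1,\infty}(\gamma)}\le C\|f\|_{L^1(\gamma)}$ for all polynomials $f$.

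This property has been studied for several particular classes of sequences. The Riesz transform $\nabla\Ls^{-1/2}$ has it, by Muckenhoupt~\cite{Mu} and Fabes, Guti\'errez and Scotto~\cite{FGS}. Bruno~\cite{Br} found a short proof, and Guti\'errez and Manfredi~\cite{GM} obtained a dimension-free constant by the method of~\cite{OSS}. The transform $\nabla^j\Ls^{-j/2}$ is of weak type $(1,1)$ for $j=2$, but not for $j\ge3$; see~\cite{FS,GMST1,PS}. Garc\'ia-Cuerva, Mauceri, Sj\"ogren and Torrea proved that multipliers of Laplace transform type are of weak type $(1,1)$, and that the negative powers of $\Ls$ are not~\cite{GMST1,GMST2}. To our knowledge, no condition on $m$ was known to be both necessary and sufficient, for any $j$ or $n$.

We solve the problem for all $m$, $j$ and $n$. The answer involves the generating functions
\[
\Phi_j(w)=\sum_{k=0}^\infty m_{k+j}\,w^{-k-1},\qquad |w|>1.
\]
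Set $\Omega=\C\setminus[-1,1]$. For $w\in\Omega$, let $b(w)$ be the minor semi-axis of the ellipse through $w$ with foci $\pm1$.

\begin{theorem}\label{thm:mult}
The operator $m(\Ls)$ is of weak type $(1,1)$ if and only if $\Phi_0$ extends holomorphically to $\Omega$ and, for some constant $A$,
\begin{equation}\label{A0}
|\Phi_0(w)|\le A\,\frac{|w|}{b(w)^2},\qquad w\in\Omega.
\end{equation}
The weak type norm is comparable to the least such $A$, with constants depending only on $n$.
\end{theorem}

The majorant in~\eqref{A0} is comparable to $\dist(w,\{0,\pm1\})/\dist(w,[-1,1])^2$; see Remark~\ref{rem:ex}.

\begin{theorem}\label{thm:riesz}
\begin{itemize}
\item[(1)] $\nabla m(\Ls)$ is of weak type $(1,1)$ if and only if $\Phi_1$ extends holomorphically to $\Omega$ and, for some constant $A$,
\begin{equation}\label{A1}
|\Phi_1(w)-\Phi_1(\bar w)|\le A\,\frac{|w|}{b(w)},\qquad w\in\Omega.
\end{equation}
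\item[(2)] $\nabla^2m(\Ls)$ is of weak type $(1,1)$ if and only if there is $\phi\in L^\infty(-1,1)$ such that
\begin{equation}\label{A2}
m_k=\int_{-1}^1r^{k-1}\phi(r)\,\dd r,\qquad k\ge2.
\end{equation}
\item[(3)] If $j\ge3$, then $\nabla^jm(\Ls)$ is of weak type $(1,1)$ only if it is the zero operator.
\end{itemize}
In {\rm(1)} and {\rm(2)} the weak type norm is comparable to the least $A$ and to $\|\phi\|_\infty$, respectively.
\end{theorem}

In particular, these classes of sequences do not depend on the dimension. Part (3) shows that no spectral multiplier, however smoothing, can repair the failure of the third order Riesz transform.

There is a counterpart for $p>1$. Sufficient conditions for $L^p$ boundedness go back to Meyer~\cite{Me}, and holomorphic functional calculus in the optimal sector is due to~\cite{GMMST1}; see also~\cite{CD}. Hebisch, Mauceri and Meda~\cite{HMM} proved that holomorphy of a function $M$ is necessary if all the operators $M(t\Ls)$, $t>0$, are uniformly bounded. Our result concerns a single operator. For $1\le p<2$ consider the lens
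\[
E_p=\{w\in\C\colon (2-p)|1-w^2|\le p(1-|w|^2)\},
\]
which reduces to $[-1,1]$ when $p=1$.

\begin{theorem}\label{thm:Lp}
Let $1\le p<2$. The operator $m(\Ls)$ is bounded on $L^q(\gamma)$ for all $q\in(p,p')$ if and only if $\Phi_0$ extends holomorphically to $\C\setminus E_p$ and, for every $q\in(p,2)$,
\begin{equation}\label{Ap}
\sup_{w\notin E_q}\dist(w,\{\pm1\})\,|\Phi_0(w)|<\infty.
\end{equation}
In this case its $L^q$ norms are bounded independently of $n$.
\end{theorem}

We do not determine the dependence on $n$ of the weak type constants, nor do we characterize boundedness for one fixed $p>1$.

The main new point is the necessity in Theorems~\ref{thm:mult} and~\ref{thm:riesz}, proved in Section~\ref{sec:nec}. Parabolic regularity turns a weak type inequality into a pointwise kernel bound. An exact formula for integrals of the Mehler kernel along lines then turns this bound into one for $\Phi_j$, without loss. Sufficiency is proved in Section~\ref{sec:suf}. There we follow the scheme of~\cite{PS,Br}, but integrate over a complex contour which depends on the point at which the kernel is evaluated. Section~\ref{sec:Lp} contains the proof of Theorem~\ref{thm:Lp}.

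\subsection{Integral kernels and elliptic coordinates}
Kernels are taken with respect to $\gamma$. Let $P_k(x,y)$ be the kernel of $\Pc_k$. For $|w|<1$, Mehler's formula gives the kernel of $w^\Ls=\sum w^k\Pc_k$:
\begin{equation}\label{mehler}
K_w(x,y)=\sum_{k\ge0}w^kP_k(x,y)=(1-w^2)^{-n/2}\exp\Big(\frac{2w\,x\cdot y-w^2(|x|^2+|y|^2)}{1-w^2}\Big).
\end{equation}
If $n=1$, then $P_k(x,y)=H_k(x)H_k(y)/(2^kk!)$, where the Hermite polynomials are defined by
\[
e_a(x):=e^{2ax-a^2}=\sum_{k\ge0}\frac{a^k}{k!}H_k(x),\qquad a\in\C .
\]
Cram\'er's inequality $|H_k(x)|\le C(2^kk!)^{1/2}e^{x^2/2}$ justifies the termwise operations on kernels below. In Sections~\ref{sec:nec} and~\ref{sec:suf}, the constants implicit in $\lesssim$ and $\approx$ depend only on $n$ and $j$.

Every $w=\xi+i\eta\in\Omega$ can be written as $w=\cosh(\mu+i\nu)$ with $\mu>0$. Then $b=b(w)=\sinh\mu$ and
\begin{equation}\label{ell}
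\xi=\cosh\mu\cos\nu,\quad \eta=b\sin\nu,\quad |w|^2=b^2+\cos^2\nu,\quad |1-w^2|=b^2+\sin^2\nu .
\end{equation}
We set $b=0$ on $[-1,1]$.

\begin{lemma}\label{lem:geo}
\begin{itemize}
\item[(1)] In $\Omega$ we have $|w|^2|1-w^2|\ge b^2(1+b^2)$.
\item[(2)] The function $b$ is nondecreasing along rays from the origin. For fixed $\xi$, it increases with $|\eta|$, while $|w|/b$ does not increase.
\item[(3)] For $w\in\Omega$ let $\varepsilon=|1-w^2|/(4+4b^2)$. Then $\max(\eta^2/b^2,\,b^2/|w|^2)\le4\varepsilon\le1$. Moreover, $b(\rho w)\ge b(w)/2$ whenever $\rho>0$ and $\rho^{-2}\le1+2\varepsilon$.
\item[(4)] If $w=(1-s)/(1+s)$ and $\vartheta=\arg s\in(-\pi/2,\pi/2)$, then
\[
|1-w^2|=\frac{4|s|}{|1+s|^2},\qquad b^2=|1-w^2|\sin^2\frac\vartheta2,\qquad 1-|w|^2=|1-w^2|\cos\vartheta,
\]
and $\dd w=-\frac12(1-w^2)\,\dd s/s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from~\eqref{ell}. For (2), use that the confocal ellipses are nested and that $|w|^2/b^2=1+\xi^2/(b^2+b^4)$. The bounds for $\varepsilon$ follow from~\eqref{ell} and (1). Further,
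\[
\frac{\xi^2}{1+b^2/4}+\frac{\eta^2}{b^2/4}=1+\frac{3b^2+12\sin^2\nu}{4+b^2}\ge1+3\varepsilon,
\]
so $\rho w$ lies outside the ellipse with minor semi-axis $b/2$. Part (4) is a computation, using $2\sqrt{1+b^2}=|1+w|+|1-w|$.
\end{proof}

The next lemma recovers the size of a function from its jump across the real axis.

\begin{lemma}\label{lem:jump}
Let $j\in\{0,1\}$. Suppose that $\Phi$ is holomorphic in $\Omega$, vanishes at infinity, and satisfies $|\Phi(w)-\Phi(\bar w)|\le|w|\,b^{j-2}$.
\begin{itemize}
\item[(1)] If $j=0$, then $|\Phi(w)|\lesssim|w|/b^2$ in $\Omega$.
\item[(2)] If $j=1$, then $|\Phi(w)-\Phi(i\theta)|\lesssim|w|/b+|\log(|w|/\theta)|$ for $w\in\Omega$, $|w|\le2$ and $0<\theta\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $h(\zeta)=\Phi(\cosh\zeta)$, $\zeta=\mu+i\nu$. The function $h(\zeta)-h(\bar\zeta)$ is harmonic for $\mu>0$, and its $\partial_\zeta$ derivative is $h'$. By~\eqref{ell}, both $|w|$ and $b$ vary by bounded factors on the disc of centre $\zeta$ and radius $\frac12\min(\mu,1)$. Hence
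\[
|h'(\zeta)|\lesssim |w|\,b^{j-2}/\min(\mu,1).
\]
If $j=0$, integrate from $\mu$ to $\infty$ with $\nu$ fixed. Since $|w|/b$ does not increase on this path, (1) follows.

Let $j=1$. By the hypothesis we may assume that $\nu\in[0,\pi]$. Define $\mu_1\ge\mu$ by $\sinh\mu_1=|w|$. Join $\mu+i\nu$ to $\mu_1+i\nu$, and this point to $\mu_1+i\pi/2$, by segments. On both of them $|\cosh\zeta|\le2|w|$. The integral of $|h'|$ over the first is $\lesssim|w|/b$. The second has length $\lesssim|\cos\nu|\le|w|$, and $|h'|\lesssim1/|w|$ on it. Thus $|\Phi(w)-\Phi(i|w|)|\lesssim|w|/b$. Finally, $|h'|\lesssim1/\mu$ on the line $\nu=\pi/2$ for $\mu\le2$, so $|\Phi(i|w|)-\Phi(i\theta)|\lesssim|\log(|w|/\theta)|$.
\end{proof}

\section{Necessary conditions}\label{sec:nec}
In this section $j\ge0$ is arbitrary and $\nabla^jm(\Ls)$ has weak type norm at most $1$. By restricting it to functions of $x_1$, we may assume that $n=1$.

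\subsection{Pointwise bounds and holomorphic continuation}
For $1/2\le\rho<1$ set
\[
N_\rho(x,y)=\sum_{k\ge0}m_{k+j}\,\rho^kP_k(x,y).
\]

\begin{lemma}\label{lem:point}
For all $x,y\in\R$,
\[
|N_\rho(x,y)|\lesssim e^{x^2}\big(|x|+(1-\rho^2)^{-1/2}\big)(1+|y|)^{-j}.
\]
\end{lemma}

\begin{proof}
Let $f$ be a polynomial and $u(t,x)=\partial_x^jm(\Ls)e^{-t\Ls}f(x)$. Then $\|u(t,\cdot)\|_{1,\infty}\le\|f\|_1$ for $t\ge0$, and
\[
\partial_tu=\tfrac12\partial_x^2u-x\,\partial_xu-ju .
\]
Fix $t>0$ and $x$. Let $R=\min(\sqrt t,(1+|x|)^{-1})$ and $I=(x-R,x+R)$. When $(t-R^2,t]\times I$ is rescaled to unit size, the coefficients of the equation are bounded by $1+j$. The local maximum principle for parabolic equations, which holds with any positive exponent~\cite[Chapter VI]{Li}, therefore gives
\[
|u(t,x)|^{1/2}\lesssim R^{-3}\int_{t-R^2}^t\int_I|u(t',x')|^{1/2}\,\dd x'\,\dd t' .
\]
The density of $\gamma$ is comparable to $e^{-x^2}$ on $I$, and $\int_I|g|^{1/2}\dd\gamma\le2\gamma(I)^{1/2}\|g\|_{1,\infty}^{1/2}$ by Kolmogorov's inequality. Hence $|u(t,x)|\lesssim R^{-1}e^{x^2}\|f\|_1$.

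With $\rho=e^{-t}$ we have $u(t,x)=\int U(x,y)f(y)\,\dd\gamma(y)$, where $U=\sum_km_k\rho^k\partial_x^jP_k$. The function $U(x,\cdot)$ is continuous and belongs to $L^2(\gamma)$. The last estimate thus extends to all $f\in L^2(\gamma)$, and yields
\[
|U(x,y)|\lesssim e^{x^2}\big(|x|+(1-\rho^2)^{-1/2}\big).
\]
Since $H_k'=2kH_{k-1}$ and $(e^{-y^2}H_{k-1})'=-e^{-y^2}H_k$,
\[
e^{-y^2}U(x,y)=\rho^j(-\partial_y)^j\big[e^{-y^2}N_\rho(x,y)\big].
\]
The function in brackets and its $y$-derivatives vanish as $y\to\pm\infty$. To conclude, integrate $j$ times, from $+\infty$ if $y\ge0$ and from $-\infty$ otherwise.
\end{proof}

\begin{lemma}\label{lem:ext}
The function $\Phi_j$ extends holomorphically to $\Omega$.
\end{lemma}

\begin{proof}
Let $G(\zeta)=\sum_km_{k+j}\zeta^k/k!$. Since $\int H_ke_a\,\dd\gamma=(2a)^k$,
\[
G(iac)=\iint N_{1/2}(x,y)\,e_{ic}(x)\,e_a(y)\,\dd\gamma(x)\,\dd\gamma(y),\qquad a,c\in\R.
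\]
The kernel is symmetric, so Lemma~\ref{lem:point} bounds it by $C(1+|x|+|y|)e^{(1-\delta)x^2+\delta y^2}$ for every $\delta\in(0,1/2)$. Consequently
\[
|G(iac)|\le C_\delta(1+|a|)e^{2\delta a^2+c^2}.
\]
For $c=\pm\sqrt{2\delta}\,a$ the exponent equals $2\sqrt{2\delta}\,|ac|$. Thus $G$ grows more slowly than any exponential on the imaginary axis. It follows that
\[
\mp i\int_0^\infty e^{\pm iw\tau}G(\mp i\tau)\,\dd\tau
\]
is holomorphic for $\pm\Im w>0$. By termwise integration it equals $\Phi_j(w)$ when $\pm\Im w>1$.
\end{proof}

For $g$ holomorphic near $[-1,1]$ we can now define
\[
\langle\kappa,g\rangle=\frac1{2\pi i}\oint\Phi_j(r)g(r)\,\dd r,
\]
where the contour surrounds $[-1,1]$ and is as close to it as we please. We have $\langle\kappa,r^k\rangle=m_{k+j}$ and
\begin{equation}\label{kappa}
\langle\kappa,K_{\rho r}(x,y)\rangle=N_\rho(x,y),\qquad \langle\kappa,(w-r)^{-1}\rangle=\Phi_j(w)\quad(w\in\Omega),
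\end{equation}
with $\kappa$ acting in the variable $r$.

\subsection{Integration along lines}
Let $j_*=\min(j,5/2)$ and
\[
\omega(w)=|w|\,b(w)^{-2}\min(b(w),1)^{j_*}.
\]

\begin{proposition}\label{prop:line}
If $w=\xi+i\eta$ with $\eta>0$, then
\[
|\Phi_j(w)-\Phi_j(\bar w)|\lesssim\int_0^\infty\frac{\eta}{\eta^2+t^2}\,\omega\big(\xi+i\sqrt{\eta^2+t^2}\big)\,\dd t .
\]
\end{proposition}

\begin{proof}
Put $q_w(r)=(r-w)(r-\bar w)=(r-\xi)^2+\eta^2$. Take $\varepsilon$ from Lemma~\ref{lem:geo}(3), and let $\rho^{-2}$ be either $1+\varepsilon$ or $1+2\varepsilon$. Write $\rho w=\cosh(\mu'+i\nu')$, and consider the line
\[
x=\tau\cos\nu',\qquad y=\tau\cosh\mu',\qquad\tau\in\R .
\]
On it $xy=\tau^2\rho\xi$ and $x^2+y^2=\tau^2(1+\rho^2|w|^2)$. Substituting in~\eqref{mehler}, we find
\[
K_{\rho r}(x,y)\,e^{-\tau^2\rho^2|w|^2}=(1-\rho^2r^2)^{-1/2}\exp\Big(-\frac{\tau^2\rho^2q_w(r)}{1-\rho^2r^2}\Big).
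\]
Therefore
\begin{equation}\label{line}
\int_\R\tau^2K_{\rho r}(x,y)\,e^{-\tau^2\rho^2|w|^2}\,\dd\tau=\frac{\sqrt\pi}{2\rho}\,(\rho^{-2}-r^2)\,q_w(r)^{-3/2}.
\end{equation}
The integral converges absolutely and uniformly for $r$ in a complex neighbourhood of $[-1,1]$. We may thus apply $\kappa$ under the integral sign, which by~\eqref{kappa} replaces $K_{\rho r}$ with $N_\rho$.

By~\eqref{ell} and Lemma~\ref{lem:geo}(3),
\[
x^2-\tau^2\rho^2|w|^2=-\tau^2b(\rho w)^2\le-\tau^2b^2/4,\qquad (1-\rho^2)^{-1/2}\lesssim\varepsilon^{-1/2}\lesssim|w|/b,
\]
where $b=b(w)$. Also $|x|\le|\tau||w|$ and $|y|\ge|\tau|$. Lemma~\ref{lem:point} now gives
\[
\big|\langle\kappa,(\rho^{-2}-r^2)q_w^{-3/2}\rangle\big|
\lesssim|w|\int_\R\tau^2\Big(|\tau|+\frac1b\Big)\min(1,|\tau|^{-j_*})\,e^{-\tau^2b^2/4}\,\dd\tau\lesssim\frac{\omega(w)}{b^2}.
\]
Subtract the expressions obtained for the two values of $\rho$. The term in $r^2$ cancels, and we get
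\begin{equation}\label{q32}
\big|\langle\kappa,q_w^{-3/2}\rangle\big|\lesssim\frac{\omega(w)}{\varepsilon b^2}\lesssim\frac{\omega(w)}{\eta^2}.
\end{equation}
Finally, let $w_t=\xi+i\sqrt{\eta^2+t^2}$, so that $q_{w_t}=q_w+t^2$. Then
\[
\frac1{\bar w-r}-\frac1{w-r}=\frac{2i\eta}{q_w(r)}=2i\eta\int_0^\infty q_{w_t}(r)^{-3/2}\,\dd t,
\]
again uniformly near $[-1,1]$. Apply $\kappa$ and use~\eqref{q32} at the points $w_t$.
\end{proof}

\subsection{Proof of the necessity in Theorems~\ref{thm:mult} and~\ref{thm:riesz}}
If $j\le1$, then $\omega\le|w|\,b^{j-2}$, and the latter function does not increase with $\eta>0$, by Lemma~\ref{lem:geo}(2). Proposition~\ref{prop:line} yields
\[
|\Phi_j(w)-\Phi_j(\bar w)|\lesssim|w|\,b(w)^{j-2},\qquad w\in\Omega.
\]
For $j=1$ this is~\eqref{A1}. For $j=0$ it implies~\eqref{A0}, by Lemma~\ref{lem:jump}(1).

If $j\ge2$, then $\omega$ extends to a bounded continuous function on $\C$. On $[-1,1]$ it equals $|\xi|$ if $j=2$, and $0$ if $j\ge3$. By Proposition~\ref{prop:line}, the harmonic function $(\Phi_j(\bar w)-\Phi_j(w))/(2\pi i)$ is bounded in the upper half-plane. It is therefore the Poisson integral of its boundary function $\psi$, which vanishes outside $[-1,1]$. Letting $\eta\to0$ in the proposition, we see that $|\psi|\lesssim\omega$ almost everywhere. The holomorphic function
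\[
\Phi_j(w)-\int_{-1}^1\frac{\psi(r)}{w-r}\,\dd r
\]
takes equal values at $w$ and $\bar w$. Hence it is constant, and the constant is $0$. This means that $m_{k+j}=\int_{-1}^1r^k\psi(r)\,\dd r$ for $k\ge0$. If $j=2$ we obtain~\eqref{A2} with $\phi(r)=\psi(r)/r$. If $j\ge3$ we obtain $m_k=0$ for all $k\ge j$, so that $\nabla^jm(\Ls)=0$.\qed

\section{Weak type $(1,1)$}\label{sec:suf}
Now $n$ is arbitrary and $j\in\{0,1,2\}$. According to the value of $j$, we assume~\eqref{A0} or~\eqref{A1} with $A=1$, or~\eqref{A2} with $\|\phi\|_\infty\le1$. It suffices to prove that the operators
\[
T_\rho=\nabla^jm(\Ls)\rho^\Ls,\qquad 1/2\le\rho<1,
\]
are of weak type $(1,1)$ uniformly in $\rho$. They have the smooth kernels $T_\rho(x,y)=\sum_km_k\rho^k\nabla_x^jP_k(x,y)$. For $x\ne\pm y$ we use the quantities
\[
\alpha=|x-y||x+y|,\qquad\beta=\frac{|x-y|}{|x+y|},\qquad S=|x-y|+|x+y|,
\]
the first two of which are taken from~\cite{Br}. Note that $\alpha\ge\big||x|^2-|y|^2\big|$. Our global region is $\{\alpha\ge1\}$. Its complement is a neighbourhood of the diagonal and of the antidiagonal; both are needed, since $(-1)^\Ls$ is the reflection in the origin.

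\subsection{Kernel estimates}
As in~\cite{GMMST1,GMMST2}, we substitute $w=(1-s)/(1+s)$. For $0<\theta\le1$, the images of the rays $\arg s=\pm\theta$ form, together with $\pm1$, a closed curve $\Gamma_\theta$. It bounds a lens around $(-1,1)$.

\begin{lemma}\label{lem:contour}
Let $g(w)=\sum g_kw^k$ be holomorphic in the unit disc and continuous on the closed lens bounded by $\Gamma_1$. For $0<\theta\le1$,
\begin{equation}\label{contour}
\Big|\sum_{k\ge0}m_{k+j}\rho^kg_k\Big|\lesssim\theta^{j-2}\sup_{|\vartheta|\le\theta}\int_{\arg s=\vartheta}|w|\,|1-w^2|^{j/2}|g(w)|\,\frac{|\dd s|}{|s|}.
\end{equation}
Moreover, $|m_{k+j}|\lesssim(k+1)^{-j/2}$, and hence the operators $T_\rho$ are uniformly bounded on $L^2(\gamma)$.
\end{lemma}

\begin{proof}
If $j=2$, the sum equals $\int_{-1}^1r\phi(r)g(\rho r)\,\dd r$, and~\eqref{contour} holds with $\vartheta=0$. Let $j\le1$. The function $\Phi_j(w/\rho)$ is holomorphic off $[-\rho,\rho]$. By Cauchy's theorem, for any constant $c$,
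\begin{equation}\label{cauchy}
\sum_{k\ge0}m_{k+j}\rho^kg_k=\frac1{2\pi i\rho}\int_{\Gamma_\theta}\big(\Phi_j(w/\rho)-c\big)g(w)\,\dd w .
\end{equation}
Take $c=0$ if $j=0$, and $c=\Phi_1(i\theta)$ if $j=1$. On $\Gamma_\theta$, Lemma~\ref{lem:geo} gives $b(w)\le\theta\lesssim|w|$ and $b(w/\rho)\ge b(w)$. In particular $|\log(|w|/(\rho\theta))|\lesssim|w|/b(w)$. By~\eqref{A0} or Lemma~\ref{lem:jump}(2),
\[
|\Phi_j(w/\rho)-c|\lesssim|w|\,b(w)^{j-2}\approx\theta^{j-2}|w|\,|1-w^2|^{j/2-1}.
\]
This and Lemma~\ref{lem:geo}(4) prove~\eqref{contour}.

Now take $g(w)=w^k$ and $\theta=1$. For $|\arg s|\le1$ we have $1-|w|^2\approx|1-w^2|\approx\min(|s|,1/|s|)$. If $j\ge1$, the right-hand side of~\eqref{contour} is therefore $\lesssim(k+1)^{-j/2}$, and we let $\rho\to1$. If $j=0$, choose $\rho=1-1/(k+2)$. On $\Gamma_1$,
\[
b(w/\rho)^2\ge\max\big(b(w)^2,|w/\rho|^2-1\big)\gtrsim\max\big(1-|w|^2,|w|^2-\rho^2\big)\gtrsim\frac1{k+1},
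\]
so that~\eqref{cauchy} gives $|m_k|\lesssim(k+1)\int_{\Gamma_1}|w|^k|\dd w|\lesssim1$. The last assertion follows from $\|\nabla^jf\|_2^2=2^j\sum_kk(k-1)\cdots(k-j+1)\|\Pc_kf\|_2^2$.
\end{proof}

Define
\[
\overline K(x,y)=(1+|x|)\,S^{n-1}\alpha^{(1-n)/2}\,e^{(|x|^2+|y|^2-\alpha)/2}\quad\text{if }\alpha\ge1,
\]
and $\overline K=0$ elsewhere. P\'erez and Soria~\cite{PS} used a majorant of this kind for the second order Riesz transforms.

\begin{proposition}\label{prop:kernel}
\begin{itemize}
\item[(1)] If $\alpha\ge1$, then $|T_\rho(x,y)|\lesssim\overline K(x,y)$.
\item[(2)] If $0<\alpha\le B$, then $\big|\nabla_y\big(e^{-|y|^2}T_\rho(x,y)\big)\big|\le C\big(|x-y|^{-n-1}+|x+y|^{-n-1}\big)$, where $C$ depends only on $n$ and $B$.
\end{itemize}
\end{proposition}

\begin{proof}
By~\eqref{mehler}, $e^{-|y|^2}K_w(x,y)=(1-w^2)^{-n/2}e^{-v\cdot v}$, where the dot product is bilinear and
\[
v=\frac{y-wx}{\sqrt{1-w^2}}=\frac{s^{-1/2}(y-x)+s^{1/2}(y+x)}2 .
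\]
Write $s=\beta e^{u+i\vartheta}$ with $u\in\R$. Then $|v|^2\le\alpha\cosh u$ and
\begin{equation}\label{modK}
|K_w(x,y)|=|1-w^2|^{-n/2}\exp\Big(\frac{|x|^2+|y|^2}2-\frac\alpha2\cos\vartheta\cosh u\Big).
\end{equation}
For $l=0,1$ we apply~\eqref{contour} to the components of
\[
g(w)=w^{-j}\,\nabla_y^l\nabla_x^j\big(e^{-|y|^2}K_w(x,y)\big).
\]
This function is holomorphic in the disc, because $\nabla_x^jP_k=0$ for $k<j$. The chain rule gives
\[
|g(w)|\lesssim|1-w^2|^{-(j+l)/2}(1+|v|)^{j+l}e^{-|y|^2}|K_w(x,y)|.
\]
In particular $g(w)\to0$ as $w\to\pm1$ within the lens, since $\alpha>0$. We obtain
\begin{multline}\label{master}
\big|\nabla_y^l\big(e^{-|y|^2}T_\rho(x,y)\big)\big|\lesssim\theta^{j-2}e^{(|x|^2-|y|^2)/2}\\
\times\sup_{|\vartheta|\le\theta}\int_\R\frac{|w|\,(1+\alpha\cosh u)^{(j+l)/2}}{|1-w^2|^{(n+l)/2}}\,e^{-\frac\alpha2\cos\theta\cosh u}\,\dd u .
\end{multline}

To prove (1), take $l=0$ and $\theta=\alpha^{-1/2}$. Since $\cos\theta\ge1-1/(2\alpha)$,
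\[
\frac\alpha2\cos\theta\cosh u\ge\frac\alpha2-\frac14+\frac{\alpha u^2}8 .
\]
Next,
\[
\frac1{|1-w^2|}\le\frac{(1+|s|)^2}{4|s|}\le e^{|u|}\frac{S^2}{4\alpha},\qquad(1+\alpha\cosh u)^{j/2}\lesssim\alpha^{j/2}e^{|u|}.
\]
We also have $\theta\lesssim(1+|x|)/S$. Indeed $S\le6|x|$ if $|y|\le2|x|$, and $\alpha\approx S^2$ otherwise. As $|\dd w/\dd\log s|\le1$, it follows that
\[
|w|\le\frac{|1-\beta|}{1+\beta}+|u|+\theta\le\frac{2|x|}S+|u|+\theta\lesssim\frac{1+|x|}S\,(1+\sqrt\alpha\,|u|).
\]
Inserting these estimates in~\eqref{master}, we get
\[
|T_\rho(x,y)|\lesssim\overline K(x,y)\,\sqrt\alpha\int_\R(1+\sqrt\alpha\,|u|)\,e^{C|u|-\alpha u^2/8}\,\dd u\lesssim\overline K(x,y).
\]

To prove (2), take $l=1$ and $\theta=1$. The exponential in front of the integral in~\eqref{master} is at most $e^{B/2}$. With $t=|s|$, the integral is at most a constant times
\[
\int_0^\infty\Big(t+\frac1t\Big)^{(n+1)/2}e^{-c(t|x+y|^2+|x-y|^2/t)}\,\frac{\dd t}t\lesssim|x+y|^{-n-1}+|x-y|^{-n-1}.\qedhere
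\]
\end{proof}

\subsection{The global majorant}
The reduction to a ring and the use of polar coordinates in the next proof come from~\cite[Lemma 4.4]{GMMST2}. The part $|y|\le2|x|$ is handled by an energy estimate.

\begin{lemma}\label{lem:major}
The operator with kernel $\overline K$ is of weak type $(1,1)$.
\end{lemma}

\begin{proof}
Let $0\le f\in L^2(\gamma)$ with $\|f\|_1=1$. Write $\int\overline K(x,y)f(y)\,\dd\gamma(y)=F_1(x)+F_2(x)$, where $F_1$ is the integral over $|y|\le2|x|$. We may assume that the level $\lambda$ is large. Set $R=\sqrt{\log\lambda}$. Since $\overline K(x,y)\lesssim(1+|x|)^ne^{|x|^2}$, the set $\{F_1+F_2>\lambda\}$ does not meet $\{|x|<R/2\}$. Moreover $\gamma(\{|x|>2R\})\lesssim1/\lambda$. It remains to consider the ring $Z=\{R/2\le|x|\le2R\}$.

\textbf{1.} Use~\eqref{modK} with $\vartheta=0$, and integrate only over $|u|\le\alpha^{-1/2}$, where $1-w^2\approx\alpha/S^2$. This gives
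\[
\overline K(x,y)\lesssim(1+|x|)\,S\int_{-1}^1K_r(x,y)\,\dd r .
\]
Hence $F_1\lesssim R^2V$ on $Z$, where $V=(I+\Ls)^{-1}(f+f(-\,\cdot))\ge0$. For $\sigma>0$, test the equation for $V$ against $W=\min(V,\sigma)$ to get
\[
\int\big(W^2+\tfrac12|\nabla W|^2\big)\,\dd\gamma\le2\sigma .
\]
The identity $\int|x|^2W^2\dd\gamma=\frac n2\int W^2\dd\gamma+\int W\,x\cdot\nabla W\,\dd\gamma$ for test functions implies, by density, the inequality
\[
\int|x|^2W^2\,\dd\gamma\le\int\big(nW^2+|\nabla W|^2\big)\,\dd\gamma.
\]
Therefore $\gamma(Z\cap\{V>\sigma\})\lesssim1/(R^2\sigma)$. Taking $\sigma$ to be a small multiple of $\lambda/R^2$, we conclude that $\gamma(Z\cap\{F_1>\lambda/2\})\lesssim1/\lambda$.

\textbf{2.} Let $|y|>2|x|$, so that $\alpha\approx S^2$. Write $x'=x/|x|$ and $y'=y/|y|$. We have
\[
\frac{|x|^2+|y|^2-\alpha}2=\frac{2(x\cdot y)^2}{|x|^2+|y|^2+\alpha}\le(x\cdot y')^2 .
\]
Thus $F_2(x)\lesssim Re^{|x|^2}h(x')$ on $Z$, where
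\[
h(x')=\int e^{-R^2(1-(x'\cdot y')^2)/4}f(y)\,\dd\gamma(y),\qquad\int_{S^{n-1}}h(x')\,\dd x'\lesssim R^{1-n}.
\]
If $x\in Z$ and $F_2(x)>\lambda/2$, then $e^{-|x|^2}\lesssim Rh(x')/\lambda$. In polar coordinates,
\[
\gamma(Z\cap\{F_2>\lambda/2\})\lesssim R^{n-2}\int_{S^{n-1}}\frac{Rh(x')}\lambda\,\dd x'\lesssim\frac1\lambda .\qedhere
\]
\end{proof}

\subsection{Proof of the sufficiency in Theorems~\ref{thm:mult} and~\ref{thm:riesz}}
We localize in the manner of~\cite{GMST1}. Partition $\R^n$ into dyadic cubes $Q$ whose sides satisfy $\ell_Q\approx(1+|y|)^{-1}$ for $y\in Q$, and let
\[
Q^*=\{x\colon\dist(x,Q\cup(-Q))\le C_0\ell_Q\}.
\]
If $\alpha<1$, then $\min(|x-y|,|x+y|)\le\min(1,1/|y|)$. We can thus choose $C_0=C_0(n)$ so that $\alpha\ge1$ whenever $y\in Q$ and $x\notin Q^*$. The sets $Q^*$ have bounded overlap, the density of $\gamma$ is comparable to a constant on each of them, and $\alpha\lesssim1$ on $Q^*\times Q$. By Proposition~\ref{prop:kernel}(1),
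\[
|T_\rho f(x)|\lesssim\sum_Q\chi_{Q^*}(x)\,|T_\rho(f\chi_Q)(x)|+\int\overline K(x,y)|f(y)|\,\dd\gamma(y).
\]
In view of Lemma~\ref{lem:major}, it is enough to show that $T_\rho$ maps $L^1(Q,\dd x)$ to $L^{1,\infty}(Q^*,\dd x)$ uniformly in $Q$ and $\rho$.

Levels below the mean of $|f|$ on $Q$ are trivial, because $|Q^*|\lesssim|Q|$. At higher levels we use the Calder\'on--Zygmund decomposition of $f$ in $Q$. The good part is controlled by the $L^2$ bound of Lemma~\ref{lem:contour}. For the bad part, discard fixed dilates of the stopping cubes together with their reflections in the origin. On the remaining set, Proposition~\ref{prop:kernel}(2) and the vanishing means give the usual $L^1$ estimate. This completes the proof.\qed

\begin{remark}\label{rem:ex}
Let $\delta(w)=\dist(w,[-1,1])$. Treating the cases $|\xi|\le1$ and $|\xi|>1$ separately in~\eqref{ell}, one finds $\delta^2\approx b^2|1-w^2|$ for $|w|\le3$. Hence $|w|/b^2\approx\dist(w,\{0,\pm1\})/\delta^2$ throughout $\Omega$.

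A multiplier of Laplace transform type, $m_k=k\int_0^1r^{k-1}\phi(r)\,\dd r$ with $|\phi|\le1$, has $\Phi_0(w)=\int_0^1\phi(r)(w-r)^{-2}\dd r$. Thus $|\Phi_0|\lesssim1/\delta$, a full power of $\delta$ better than~\eqref{A0} requires. For $t>0$ and an integer $N\ge0$, the generating function of $\Ls^Ne^{-t\Ls}$ is rational, with a single pole at $e^{-t}$ of order $N+1$. This operator is therefore of weak type $(1,1)$ exactly when $N\le1$.

For $\nabla\Ls^{-1/2}$ we have $m_{k+1}=\pi^{-1/2}\int_0^1r^k(-\log r)^{-1/2}\dd r$, with a density $\lesssim(1-r^2)^{-1/2}$. Hence $|\Phi_1(w)-\Phi_1(\bar w)|\lesssim|1-w^2|^{-1/2}\le|w|/b$, and we recover the theorem of~\cite{Mu,FGS}. The operator $\nabla^2\Ls^{-1}$ corresponds to $\phi=\chi_{(0,1)}$ in~\eqref{A2}.
\end{remark}

\begin{remark}
Write $w=(z+z^{-1})/2$ with $0<|z|<1$, and $\Phi_0(w)=wz^2g(z)$. Then~\eqref{A0} says that $g$ is holomorphic in the unit disc and $(1-|z|^2)^2|g(z)|\le4A$. Every such $g$ produces a bounded sequence, by the proof of Lemma~\ref{lem:contour}. The space of weak type $(1,1)$ multipliers of $\Ls$ is thus isomorphic to this classical growth space.
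\end{remark}

\section{Multipliers of $L^p(\gamma)$}\label{sec:Lp}
For $1<q<2$ let $\theta_q=\arccos(2/q-1)$. By Lemma~\ref{lem:geo}(4), $E_q$ is the closure of the image of the sector $|\arg s|\le\theta_q$. Equivalently, it is the intersection of the two closed discs $D_q^\pm$ with centres $\pm i\cot\theta_q$ and radius $1/\sin\theta_q$. We use two known results.
\begin{itemize}
\item[(a)] If $w\in E_q$, then $w^\Ls$ is a contraction on $L^q(\gamma)$ (Epperson~\cite{Ep}).
\item[(b)] If $\psi>\pi/2-\theta_q$, and $F$ is holomorphic in the sector $|\arg z|<\psi$, continuous at $0$ and bounded by $1$, then $\|F(\Ls)\|_{L^q\to L^q}\le C(q,\psi)$ (\cite{GMMST1,CD}).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
For the necessity we may take $n=1$. We test on exponentials, as is customary in complex hypercontractivity. Fix $q\in(p,2)$, let $M$ be the norm of $m(\Ls)$ on $L^q(\gamma)$, and set $G(\zeta)=\sum m_k\zeta^k/k!$. For $a,c\in\C$,
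\[
G(2ac)=\int(m(\Ls)e_a)\,e_c\,\dd\gamma,\qquad\|e_a\|_q=\exp\Big(\frac q2|a|^2+\frac{q-2}2\Re a^2\Big).
\]
Choose $c=\pm i\sqrt{q-1}\,a$, so that $\|e_c\|_{q'}=\|e_a\|_q$. H\"older's inequality gives, for both signs,
\[
|G(\zeta)|\le M\exp\Big(\frac{|\zeta|}{\sin\theta_q}+\Re(\pm i\zeta\cot\theta_q)\Big),\qquad\zeta\in\C .
\]
Now $\Phi_0$ is the Borel transform of $G$, and is continued by the integrals $\int e^{-w\zeta}G(\zeta)\,\dd\zeta$ along rays from the origin. Taking the ray on which $(w\mp i\cot\theta_q)\zeta>0$, we see that $\Phi_0$ extends to the complement of $D_q^\pm$ and satisfies $|\Phi_0(w)|\le M/\dist(w,D_q^\pm)$ there. The two extensions agree on the connected set $\C\setminus(D_q^+\cup D_q^-)$. So $\Phi_0$ extends to $\C\setminus E_q$ for all $q\in(p,2)$, and hence to $\C\setminus E_p$. If $q<\tilde q<2$ and $w\notin E_{\tilde q}$, then
\[
\max_\pm\dist(w,D_q^\pm)\ge c(q,\tilde q)\dist(w,\{\pm1\}),
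\]
since the boundaries of the two lenses meet only at $\pm1$, at a positive angle. This proves~\eqref{Ap}.

For the sufficiency, by duality it is enough to consider $q\in(p,2)$. Choose $q_1\in(p,q)$ and $\theta'\in(\theta_{q_1},\theta_q)$. Take $\varepsilon\in(0,1/2)$ so small that $|\arg(-\log w)|\le\theta'$ whenever $w\in\partial E_{q_1}$ and $0<|w-1|\le\varepsilon$. Let $\Gamma$ be the boundary of the union of $E_{q_1}$ with the discs of radius $\varepsilon$ centred at $\pm1$. Then
\begin{equation}\label{mk}
m_k=\frac1{2\pi i}\int_\Gamma\Phi_0(w)\,w^k\,\dd w .
\end{equation}
By (a), the part of $\Gamma$ lying on $\partial E_{q_1}$ contributes a bounded operator on $L^q(\gamma)$. The arc around $1$ contributes $F(\Ls)$, where $F(z)=\frac1{2\pi i}\int\Phi_0(w)w^z\,\dd w$ is entire.

Fix $\psi$ with $\pi/2-\theta_q<\psi<\pi/2-\theta'$, and let $|\arg z|\le\psi$ and $|z|>1/\varepsilon$. Deform the arc into the concentric arc of radius $1/|z|$ and two pieces of $\partial E_{q_1}$. On the new arc $|w^z|\le C$, and on the two pieces $|w^z|\le e^{-c|z||w-1|}$. Since $|\Phi_0(w)|\le C/|w-1|$ on this path, $F$ is bounded in the sector, and (b) applies. The arc around $-1$ contributes an operator of the same kind, composed with the isometry $(-1)^\Ls$. None of the bounds depends on $n$.
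\end{proof}

As an application we find all spectral projections of $\Ls$ that are bounded on $L^p(\gamma)$.

\begin{corollary}
Let $1<p<\infty$, $p\ne2$. If $m(\Ls)$ is bounded on $L^p(\gamma)$, then $m_{k+2}-m_k=O(1/k)$. Consequently, $\sum_{k\in J}\Pc_k$ is bounded on $L^p(\gamma)$ if and only if $J$ differs by a finite set from the empty set, the even integers, the odd integers, or all the nonnegative integers.
\end{corollary}

\begin{proof}
By duality we may assume $p<2$, and by interpolation Theorem~\ref{thm:Lp} applies. The function $(w^2-1)\Phi_0(w)$ is bounded on the contour in~\eqref{mk}, uniformly in $\varepsilon$. Letting $\varepsilon\to0$, we obtain
\[
|m_{k+2}-m_k|\le C\int_{\partial E_{q_1}}|w|^k\,|\dd w|=O(1/k).
\]
A sequence of zeros and ones with this property is eventually $2$-periodic. Conversely, $(-1)^\Ls$ and each $\Pc_k$ are bounded on $L^p(\gamma)$.
\end{proof}

\end{document}
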